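\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\PP{\mathbb P}
\def\cP{\mathcal P}\def\cL{\mathcal L}\def\cZ{\mathcal Z}\def\cG{\mathcal G}
\def\cC{\mathcal C}\def\cF{\mathcal F}\def\e{\mathrm e}\def\eps{\varepsilon}
\def\SL{\operatorname{SL}}\def\SO{\operatorname{SO}}\def\dist{\operatorname{dist}}

\title[Diffusion in a union of lattices]{Diffusion and the Green--Kubo formula for the Lorentz gas in a union of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Boltzmann-Grad limit of the Lorentz gas in a union of $N\geq2$ incommensurable lattices is a random flight process with power-law free path lengths. This limit concerns only a bounded number of collisions. We prove that, for almost every such union in every dimension $d\geq2$, it also determines the transport at arbitrarily long times. Once a vanishing fraction of nearly coincident scatterers is removed, the trajectory converges to Brownian motion at each fixed small radius, even if the horizon is infinite. The diffusion matrix tends to the Green--Kubo matrix of the flight process, and the limits of long time and low density may be taken in either order, or jointly at any relative speed. The proof finds an exactly reversible random walk inside the billiard dynamics, with estimates that are uniform in the radius.
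\end{abstract}

\maketitle

\section{Introduction}

Let a point particle move with unit speed in $\R^d$, $d\geq2$, and be reflected elastically by balls of radius $\rho$ placed at the points of a set $\cP$ of density one. This is the Lorentz gas. If $q(t)$ is the position at time $t$, then
\begin{equation}
Q_\rho(t)=\rho^{d-1}\bigl(q(\rho^{1-d}t)-q(0)\bigr)
\end{equation}
is the displacement on the scale of the mean free path. Kinetic theory computes a diffusion coefficient by letting first $\rho\to0$ and then $t\to\infty$. The diffusion coefficient of an actual medium is defined at fixed $\rho$. To justify the computation one must show that the latter exists, and that the two agree at low density.

The Boltzmann-Grad limit $\rho\to0$ is known for Poisson configurations \cite{Gal,Spohn,BBS}, for lattices \cite{partII}, and for a large class of other point sets \cite{kinetic}. At fixed $\rho$, central limit theorems are known for the planar periodic gas \cite{BS,SV} and its local perturbations \cite{DSV}, and since recently for the three-dimensional periodic gas with finite horizon \cite{CCL}. For the largely open aperiodic case see \cite{CL,DL}. Joint limits have been obtained when $t$ and $\rho$ are suitably related: by B\'alint, Bruin and Terhesiu \cite{BBT} for the planar periodic gas, which is superdiffusive, and by Lutsko and T\'oth \cite{LT} for the Poisson gas in dimension three, for almost $\rho^{-2}$ collisions (cf.\ also \cite{MW}).

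Here we study the configurations introduced by Marklof and Str\"ombergsson in \cite{MS},
\begin{equation}\label{union}
\cP=\bigcup_{i=1}^N\cL_i,\qquad \cL_i=\overline n_i^{-1/d}(\Z^d+\omega_i)M_i,\qquad \overline n_1+\dots+\overline n_N=1 .
\end{equation}
Throughout, $N\geq2$ and the $M_i\in\SL(d,\R)$ are pairwise incommensurable: no $M_iM_j^{-1}$ with $i\neq j$ is a multiple of a rational matrix. It is shown in \cite{MS} that the limiting density of the free path length has a tail $\xi^{-N-2}$. Convergence to the flight process proposed there was proved by Palmer and Str\"ombergsson \cite{PS}. This process has a finite diffusion matrix $\Sigma_0$.

We will show that, for almost every union, the gas at fixed small $\rho$ is diffusive with a matrix $\Sigma_\rho$, that
\begin{equation}
\Sigma_\rho\to\Sigma_0\qquad\text{as }\rho\to0,
\end{equation}
and that $T^{-1/2}Q_\rho(Tt)$ converges to Brownian motion as $\rho\to0$ and $T\to\infty$ in any manner; see Theorems \ref{fixed}--\ref{moment} in Section \ref{sec:IP}. There are two restrictions. The starting point is averaged over the medium, and scatterers lying very close to another one are removed. For the unmodified gas we obtain the Brownian limit for up to $\rho^{-d+\eps}$ collisions (Corollary \ref{cor}).

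The main step is to find renewal times at which the particle performs a reversible random walk. The method of \cite{KV,DFGW} then gives the result at fixed radius, and a Poincar\'e inequality for the walk allows us to exchange the limits (Section \ref{sec:walk}). That inequality comes from the equidistribution theorem of \cite{MS} (Section \ref{sec:vis}). In place of the usual growth lemma we count itineraries (Sections \ref{sec:poly} and \ref{sec:count}), which needs no assumption on complexity. The renewal times are constructed in Section \ref{sec:renew}. We borrow the description of orbits as shortest paths from \cite{BFK} and the monotone quadratic form from \cite{Woj}. The use of variable windows and random bonds to produce regeneration goes back to \cite{FK,Lalley,Berbee,Kalikow}.

\section{Invariance principles}\label{sec:IP}

Fix $\kappa\in(0,1)$. We remove each point of $\cL_j$ which is closer than $\rho^{1-\kappa}$ to some $\cL_i$ with $i<j$, and place scatterers at the remaining points. The removed fraction tends to zero with $\rho$ (see the proof of Lemma \ref{good}).

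Let $\Omega$ be the closure of the set of translates of $(\cL_1,\dots,\cL_N)$ in the torus of all shifts $(\omega_1,\dots,\omega_N)$. It carries a unique translation invariant probability measure. We pick the configuration from this measure, conditioned on the origin being outside the scatterers, and start the particle at the origin in a uniformly random direction. The resulting probability is denoted $\PP$. It describes a starting point chosen uniformly in a very large ball of the fixed medium.

Let $q_j$ be the collision points, and put $s_j=\rho^{d-1}(q_{j+1}-q_j)$ and $\xi_j=|s_j|$. The collision map preserves the Liouville measure $\lambda$, which has density $c\,dq\,dv$, where $c$ is the cosine of the angle between the velocity and the normal. Averaging over $\Omega$ gives a stationary probability measure $\mu$ for the system seen from a collision. The law under $\PP$ of the system seen from the first collision is $\mu$ weighted by $\xi_{-1}$. Expectations refer to $\mu$ unless stated otherwise.

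\begin{thm}\label{fixed}
There is $\rho_0>0$ with the following property. If $\rho<\rho_0$ and $\E\,\xi_0^p<\infty$ for some $p>2$, then as $T\to\infty$ the process $T^{-1/2}Q_\rho(Tt)$ converges in distribution, under $\PP$ and locally uniformly in $t$, to a Brownian motion with positive definite covariance matrix $\Sigma_\rho$.
\end{thm}

The limiting flight process is a Markov chain whose state is the lattice involved in a collision together with the velocities before and after it. Its kernels $\Phi_0^{(i\to j)}(\xi,w,z)$ are given in \cite[Section 5]{MS}. They are bounded below for small $\xi$, because the single-lattice kernel is $\zeta(d)^{-1}+O(\xi)$ \cite{partIV}. The chain therefore satisfies Doeblin's condition. Its stationary path segments $s_j^0$ (row vectors) are exponentially mixing and square integrable, and obey the central limit theorem. The covariance per unit time is the Green--Kubo sum
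\begin{equation}
\Sigma_0=\frac1{\E|s^0_0|}\sum_{j\in\Z}\E\bigl({}^{\mathrm t}s_0^0\,s_j^0\bigr).
\end{equation}

\begin{thm}\label{joint}
Assume that $\limsup_{\rho\to0}\E\,\xi_0^p<\infty$ for some $p>2$. Then $\Sigma_\rho\to\Sigma_0$ as $\rho\to0$, and $\Sigma_0$ is positive definite. If $\rho\to0$ and $T\to\infty$ at arbitrary rates, then $T^{-1/2}Q_\rho(Tt)$ converges in distribution to Brownian motion with covariance matrix $\Sigma_0$.
\end{thm}

\begin{thm}\label{moment}
For almost every $(M_1,\dots,M_N)$ and all shifts $\omega_i$, the assumption of Theorem \ref{joint} holds for every $p<5/2$.
\end{thm}

The moment condition is not automatic. If all the lattices have a rational hyperplane in common, then for small $\rho$ there are free slabs and $\E\,\xi_0^2=\infty$. On the other hand it allows an infinite horizon: for $N<d$ and small $\rho$, almost every union has free lines, in a direction orthogonal to one dual vector of each lattice.

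\begin{cor}\label{cor}
For almost every $(M_1,\dots,M_N)$ and every $\eps>0$, the last assertion of Theorem \ref{joint} holds for the gas with no scatterers removed, provided $T\leq\rho^{-d+\eps}$.
\end{cor}

\begin{proof}
Almost surely each lattice is dense modulo each of the others, so the removed points have density $O(\rho^{d(1-\kappa)})$. The two trajectories thus agree up to macroscopic time $Tt$ with probability $1-O(Tt\rho^{d(1-\kappa)})$. Take a rational $\kappa<\eps/d$.
\end{proof}

The theorem of \cite{PS} states that, for each fixed union \eqref{union} and absolutely continuous macroscopic initial data, the successive path segments converge in distribution to those of the flight process. We use it in the following form.
\begin{enumerate}
\item[(BG)] For each $n$, the image of $\lambda$ under the map $(\rho^{d-1}q_0,s_0,\dots,s_{n-1})$, suitably normalised, converges vaguely, in probability on $\Omega$, to the product of Lebesgue measure and the law of $(s_0^0,\dots,s^0_{n-1})$.
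\end{enumerate}
To deduce (BG), restrict to initial data whose first flight is shorter than $\delta$. This yields $\lambda$ weighted by $\min(\xi_{-1}/\delta,1)$. The weight differs from $1$ on a set of measure $O(\delta)+o(1)$, and we let $\delta\to0$. A removed scatterer is met with probability $o(1)$.

\emph{From now on lengths are measured in units of $\rho$.} Put
\begin{equation}
a=\rho^{-1},\qquad K=a^\kappa,\qquad \ell=a^d,\qquad \Lambda_i=a\cL_i .
\end{equation}
The scatterers are unit balls, and the mean free path is of order $\ell$. The set $\cZ$ of centres is $K$-separated and contains $\Lambda_1$. We write $\Lambda_i^0$ for the lattice of which $\Lambda_i$ is a translate, and $\Lambda_i^*$ for its dual. We always take $\rho$ sufficiently small. Implied constants, and the constants $C$ and $\beta>0$ (which may change from line to line), do not depend on $\rho$ or on the point of $\Omega$. A cone of angle $O(\sigma+1/t)$ contains
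\begin{equation}\label{cone}
\ll(1+t/a)(1+\sigma t/a)^{d-1}
\end{equation}
centres within distance $2t$ of its apex.

\section{Moments of the free path length}

Khinchin's transference theorem \cite[Chapter XI]{Cassels} says the following. If $\Gamma\subset\R^n$ is a lattice, $B$ a symmetric convex body, and $(x+B)\cap\Gamma=\emptyset$, then some non-zero $k\in\Gamma^*$ satisfies
\begin{equation}\label{Kh}
\sup_{y\in B}|k\cdot y|\ll_n\dist(k\cdot x,\Z).
\end{equation}
Call a direction $v$ \emph{$(i,t)$-flat} if the box $\{|k|\leq C,\ |k\cdot v|\leq C/t\}$ contains a non-zero $k\in\Lambda_i^*$. By \eqref{Kh}, this is the case if some cylinder of direction $v$, length $t/2$ and radius $1/2$ misses $\Lambda_i$. In particular a free flight of length $t$ has a $(1,t)$-flat direction. Note that
\begin{equation}\label{dualsum}
\sum_{k\in\Lambda_i^*,\ 0<|k|\leq C}|k|^{-1}\ll\ell .
\end{equation}

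\begin{lem}\label{flat}
The $(1,t)$-flat directions make up a proportion $O(\ell/t)$ of any cone of angle $\theta\geq K^{-1/2}$.
\end{lem}

\begin{proof}
We may assume $t\geq\ell$. A vector $k$ contributes measure $O(\theta^{d-2}/(t|k|))$, and contributes only if it is orthogonal to the axis up to an angle $O(\theta)$. There are $O((as)^{d-1}(1+\theta as))$ such $k$ with $|k|\asymp s$. The sum over dyadic $s$ is $\ll\theta^{d-2}t^{-1}(a^{d-1}\log a+\theta\ell)\ll\theta^{d-1}\ell/t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moment}]
It suffices to show that, under $\PP$, the first flight exceeds $t=s\ell$ with probability $O(s^{-3/2})$ for $s\geq1$, since this gives $\mu(\xi_0>s)\ll s^{-5/2}$. Fix $M_1$ and let the second lattice be Haar distributed. The direction $v$ of such a flight lies in the set $A$ of $(1,t)$-flat directions, and $|A|\ll1/s$.

The middle third of the flight contains a point $x$ at distance at least $2\beta a$ from $\Lambda_1$. A point $y\in\Lambda_2$ with $y-x$ within $\beta a$ of $\Lambda_1^0$ has not been removed, so it cannot lie within distance $1/2$ of the flight. Fix $y_0\in\Lambda_2$. We apply \eqref{Kh} to the lattice $\{(y,y-u):y\in\Lambda_2^0,\ u\in\Lambda_1^0\}$, the point $(x-y_0,x-y_0)$, and the product of a cylinder of length $t/2$ with the ball of radius $\beta a$. The dual vectors are $(k_1+k_2,-k_1)$ with $k_i\in\Lambda_i^*$, and their product with our point is $k_2\cdot(x-y_0)$. Hence there are $k_1$ and $k_2\neq0$ with
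\[
|k_1|\ll1/a,\qquad |k_1+k_2|\ll1,\qquad |(k_1+k_2)\cdot v|\ll1/t .
\]
Let $A'$ be the set of such $v$. There are $O(1)$ choices of $k_1$, so by Siegel's mean value formula $|A\cap A'|$ has mean $O(s^{-2})$. The Borel--Cantelli lemma, applied to dyadic $\rho$ and $s$, gives almost surely $|A\cap A'|\ll s^{-2}(\log a)^2(\log 2s)^2$. This settles the range $s\geq a^{\alpha}$, for any fixed $\alpha>0$.

Let $s<a^\alpha$ with $\alpha$ small. The flight meets a removed ball of $\Lambda_2$ with probability $O(s\rho^{d(1-\kappa)})=O(s^{-2})$. Otherwise $v$ is $(2,t)$-flat. Then $\cL_2^*g_v$ has a non-zero vector of length $O(s^{-1/d})$, where $g_v\in\SL(d,\R)$ rotates $v$ to $e_1$ and then makes the box round. This condition defines an $\SO(d)$-invariant set of measure $O(1/s)$ in the space of lattices. By the decay of matrix coefficients on that space, the covariance of the conditions for $v$ and $v'$ is
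\[
\ll\|g_v^{-1}g_{v'}\|^{-\beta}\ll(a^d|v\wedge v'|)^{-\beta}.
\]
So the measure of the set of $v\in A$ satisfying the condition has mean $O(s^{-2})$ and variance $O(a^{-\beta})$. If $\alpha<\beta/5$, Chebyshev's inequality and Borel--Cantelli show that it is almost surely $O(s^{-2})$.
\end{proof}

\section{A reversible random walk}\label{sec:walk}

The \emph{itinerary} of an orbit is the sequence $z_j\in\cZ$ of centres of the balls it hits. The following result requires no moment condition. Its proof occupies Sections \ref{sec:vis}--\ref{sec:renew}.

\begin{thm}\label{renewal}
Using additional randomness, one can mark certain collisions as \emph{renewals}, by a rule invariant under translations, time shifts and time reversal, so that the following holds.
\begin{enumerate}
\item[(i)] The $\mu$-probability that there is no renewal at the times $0,\dots,n$ is $O(\e^{-\beta n})$.
\item[(ii)] Given the configuration, and given a renewal at $z$ at time $0$, the past and the future of the marked itinerary are independent.
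\item[(iii)] Renewals occur only on a set $\cG\subset\cZ$, depending covariantly on the configuration. For a constant $\eps_0>0$, every ball of radius $\eps_0\ell$ contains $\gg\ell^{d-1}$ points of each $\cG\cap\Lambda_i$. Let $\mathsf c(z,z')$ be the $\lambda$-measure of the renewals at $z$ whose next renewal is at $z'$. Then $\mathsf c(z,z')\gg\ell^{1-d}$ whenever $z,z'\in\cG$ come from different lattices and $|z-z'|\leq4\eps_0\ell$.
\end{enumerate}
\end{thm}

Let $\mu^*$ be $\mu$ conditioned on a renewal at time $0$, an event of probability $\gg1$. We write $\E^*$ and $\|\cdot\|$ for its expectation and $L^2$ norm. By (ii) and time reversal, the centres $W_0,W_1,\dots$ at successive renewals form a random walk with symmetric conductances $\mathsf c(z,z')$. By (iii), $\sum_{z'}\mathsf c(z,z')\asymp1$ on $\cG$. A function $f(z)$ is \emph{stationary} if it depends only on the configuration seen from $z$. The transition operator $P$ is self-adjoint on square integrable stationary functions. Put $\nabla f=f(W_1)-f(W_0)$.

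Join two points of $\cG$ by chains of bounded length whose links are as in (iii), and average over the intermediate points. This gives, for each $R$, the Poincar\'e inequality
\begin{equation}\label{Poin}
\ell^{2-2d}\int_\Omega\sum_{z,z'\in\cG,\ |z|,|z'|\leq R\ell}\bigl(f(z)-f(z')\bigr)^2\ll_R\|\nabla f\|^2 .
\end{equation}
It holds equally for a stationary function plus a linear one. For a fixed smooth bump function $\psi$, positive on the unit ball, set
\[
\bar f(Q)=\sum_{z\in\cG}\psi(Q-z/\ell)f(z)\Big/\sum_{z\in\cG}\psi(Q-z/\ell).
\]
By \eqref{Poin},
\begin{equation}\label{smooth}
\|f(W_0)-\bar f(q_0/\ell)\|\ll\|\nabla f\|,\qquad \int_\Omega\sup_{|Q|\leq R}|\operatorname{grad}\bar f(Q)|^2\ll_R\|\nabla f\|^2 .
\end{equation}

In the rest of this section constants may also depend on a bound for $\E\,\xi_0^p$. Fix $2<p_2<p_1<p$ and a unit vector $e$, and put
\[
S_n=e\cdot(q_n-q_0)/\ell,\qquad V=e\cdot(W_1-W_0)/\ell .
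\]
By (i) and H\"older's inequality, the sum of the $\xi_j$ up to the next renewal is bounded in $L^{p_1}$, and hence so is $V$. Let $\varphi(W_0)$ be the conditional mean of $V$ given the configuration. Reversibility gives $\E^*(V\nabla f)=-2\langle\varphi,f\rangle$ and $\|\nabla f\|^2=2\langle f,(1-P)f\rangle$. So the spectral measure $\nu$ of $\varphi$ for the operator $1-P$ satisfies $\int s^{-1}d\nu(s)\ll1$.

Following \cite{KV,DFGW}, define for $0<u\leq1$
\[
f_u=(u+1-P)^{-1}\varphi,\quad D_u=V+\nabla f_u-uf_u(W_0),\quad \delta(u)^2=\int\frac{u^2\,d\nu(s)}{s(u+s)^2}.
\]
The $D_u$ are martingale differences. They converge in $L^2$ to a limit $D$ as $u\to0$, and
\begin{equation}\label{Du}
\|D-D_u\|\ll\delta(u),\qquad\|D_u\|_{p_1}+\|f_u\|_{p_1}\ll1/u .
\end{equation}
The smoothing of $e\cdot z/\ell+f_u(z)$ has mean gradient $e$, so \eqref{smooth} shows that $\|D\|\gg1$.

Let $\mathcal M_n$ be the sum of the differences $D$ attached to the renewals at times $0\leq j<n$. Under $\mu$ this is a martingale with stationary increments. The filtration at time $n$ is generated by the configuration and the marked itinerary up to the first renewal at or after $n$. We have $\E\mathcal M_n^2=n\sigma_\rho^2$ with $\sigma_\rho\gg1$. Reversible chains satisfy the maximal inequality
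\[
\E^*\max_{k\leq n}\Bigl(\sum_{i<k}h(W_i)\Bigr)^2\ll n\langle h,(1-P)^{-1}h\rangle,
\]
by the forward-backward martingale decomposition (cf.\ \cite{KLO}). Apply this to $h=uf_u$, and Doob's inequality to $D-D_u$. Seen from the first renewal, $\mu$ has a density with respect to $\mu^*$ that is bounded in $L^2$, by (i). Hence
\begin{equation}\label{approx}
\E\max_{j\leq n}|S_j-\mathcal M_j|\ll\delta(u)\sqrt n+u^{-1}n^{1/p_1}.
\end{equation}
In particular $\E|S_n|\ll\sqrt n$. Interpolating with $\|S_n\|_p\ll n$, we get
\begin{equation}\label{sub}
\|S_n\|_{p_2}\ll n^{1-\beta}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{fixed}]
If $\nabla f=0$, then by \eqref{Poin} $f$ is a translation invariant function on $\Omega$, hence constant. So the walk is ergodic, and with it the marked collision process. The invariance principle for stationary ergodic martingales \cite{HH} applies to $\mathcal M_n$, which is linear in $e$. As $\delta(u)\to0$ for $u\to0$, \eqref{approx} transfers it to $S_n$. The ergodic theorem for the $\xi_j$ converts collision number into time, and gives $e\Sigma_\rho{}^{\mathrm t}e=\sigma_\rho^2/\E\,\xi_0$. By ergodicity the limit is unaffected by the weight $\xi_{-1}$ \cite{Zwei}.
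\end{proof}

For Theorem \ref{joint} we need $\delta(u)\to0$ uniformly in $\rho$. The next lemma rules out a contribution from slow modes that the Boltzmann-Grad limit does not see.

\begin{lem}\label{slow}
Under the assumption of Theorem \ref{joint}, we have for each fixed $n$, as $\rho\to0$ and uniformly in stationary $f$,
\[
|\E^*(V\nabla f)|\ll(n^{-\beta}+o(1))\|\nabla f\|+n\|(1-P)f\| .
\]
\end{lem}

\begin{proof}
Normalise $\|\nabla f\|=1$ and write $\vartheta=\|(1-P)f\|$. Let $Y_j$ be the centre at the first renewal at or after time $j$. Put $F_n=f(Y_n)-f(Y_0)$ and $X_n=e\cdot(Y_n-Y_0)/\ell$. Then $X_n-S_n$ is bounded in $L^{p_1}$. Splitting off the martingale part shows that $\|F_n\|_2\ll\sqrt n+n\vartheta$. We evaluate $\E(F_nX_n)$ in two ways.

Let $1<r<2$. By H\"older's inequality, the $r$th power of the increment of $\bar f$ along a flight is at most $\xi_0^{r-1}$ times the integral of $|\operatorname{grad}\bar f|^r$ along the flight. Take expectations and pass to the invariant measure of the flow. By Lemma \ref{flat}, the average of $\xi^{r-1}$ over the flights through \emph{any} given point is $O(1)$. So by \eqref{smooth} the increment is bounded in $L^r$. Summing up to the next renewal, and using (i) and \eqref{smooth}, we see that $f(Y_0)-\bar f(q_0/\ell)$ is bounded in $L^r$ for each $r<2$. With \eqref{sub} this gives
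\[
\E(F_nX_n)=\E\bigl[S_n\bigl(\bar f(q_n/\ell)-\bar f(q_0/\ell)\bigr)\bigr]+O(n^{1-\beta}+n\vartheta).
\]
The expectation on the right tends to zero with $\rho$. Indeed, the moment bounds allow us to insert a smooth cutoff in $(q_n-q_0)/\ell$. Average over $q_0/\ell$ against $\psi$. By \eqref{smooth}, the integrand is a Lipschitz function of $(q_0/\ell,q_n/\ell)$ whose norm is bounded in $L^2(\Omega)$. Thus (BG) lets us replace $(q_n-q_0)/\ell$ by a variable independent of the configuration and of $q_0$. Finally $\bar f(Q')-\bar f(Q)$ has mean zero for fixed $Q,Q'$, by stationarity. Therefore
\begin{equation}\label{first}
\E(F_nX_n)=O(n^{1-\beta}+n\vartheta)+o(1).
\end{equation}

Next expand the product in the increments $g_j=F_{j+1}-F_j$ and $x_i=X_{i+1}-X_i$, which vanish except at renewals. The diagonal terms give $n\,\mu(\text{renewal})\,\E^*(V\nabla f)$. For $j>i$, (ii) gives $\E(g_jx_i)=O(\vartheta)$. For the remaining terms, let $g^-$ be the increment of $f$ over the renewal interval ending at time $0$, and $t$ the length of that interval; put $g^-=0$ if $0$ is not a renewal. By stationarity,
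\[
\sum_{0\leq j<i<n}\E(g_jx_i)=\sum_{m=1}^n\E\bigl(g^-X_{(m-t)_+}\bigr)
=\sum_{m=1}^n\E(g^-X_m)-\sum_{s\geq0}\E\bigl(g^-1_{t>s}X_{(n-s)_+}\bigr).
\]
Given a renewal at $0$, the variable $g^-$ is independent of the future and has conditional mean $(1-P)f$. So the first sum on the right is $O(n^2\vartheta)$. The second is $O(n^{1-\beta})$, by (i), \eqref{sub} and H\"older's inequality. Comparing with \eqref{first} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{joint}]
Apply Lemma \ref{slow} to $f=h(1-P)\varphi$, where $h(s)=s^{-1}1_{[s_0,s_1]}(s)$. With $I=\int_{[s_0,s_1]}s^{-1}d\nu$ we obtain $\sqrt I\ll n^{-\beta}+o(1)+n\sqrt{s_1}$, uniformly in $s_0>0$. Hence
\[
\lim_{u\to0}\limsup_{\rho\to0}\delta(u)=0 .
\]
By \eqref{approx}, $n^{-1/2}\max_{j\leq n}|S_j-\mathcal M_j|\to0$ in $L^1$ as $\rho\to0$ and $n\to\infty$. By \eqref{Du} and Burkholder's inequality, the variables $\mathcal M_k^2/k$ are uniformly integrable as $\rho\to0$, uniformly in $k$. Now let first $\rho\to0$ and then $k\to\infty$ in $\sigma_\rho^2=\E\mathcal M_k^2/k$. By (BG) and the central limit theorem for the flight process we get $\Sigma_\rho\to\Sigma_0$. The limit is positive definite since $\sigma_\rho\gg1$.

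Consider a bounded continuous function of $k$ successive path segments. Its average over $m$ consecutive blocks of length $k$ converges in $L^1$ to its mean for the flight process, as $\rho\to0$ and $m\to\infty$ at arbitrary rates. Indeed, by stationarity the error is at most the error for $m_0$ blocks plus $O(m_0/m)$, and for fixed $m_0$ we may use (BG) and the mixing of the flight process.

Applied to truncations of $\xi_0$, this gives the law of large numbers for the elapsed time. Apply it also to truncations of $S_k^2/k$, and let $k\to\infty$ sufficiently slowly. We find that the martingale $n^{-1/2}\mathcal M_{ik}$, $ik\leq nt$, has quadratic variation converging in probability to $t\lim\sigma_\rho^2$. Lindeberg's condition follows from uniform integrability. The weight $\xi_{-1}$ is bounded in $L^2$ and is, up to $o(1)$, a function of the past itinerary. So these facts persist under $\PP$, and the invariance principle for martingale arrays \cite{HH} completes the proof.
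\end{proof}

\section{Visibility}\label{sec:vis}

We turn to the proof of Theorem \ref{renewal}. A pair of points of $a\cP$ is \emph{clear} if no third point lies within distance $3$ of the segment joining them. Given $\eta,\eps>0$, put $H=\eps^d\ell^{d-1}$. Call $z\in\cZ\cap\Lambda_i$ \emph{good} if, among the points of the other lattices within distance $\eps\ell$ of $z$, all but at most $\eta H$ belong to $\cZ$ and form a clear pair with $z$.

\begin{lem}\label{good}
For each $\eta>0$ there is $\eps\in(0,\eta)$ such that, for small $\rho$, every ball of radius $\eps\ell$ contains at most $\eta H$ points of $a\cP$ which are not good.
\end{lem}

\begin{proof}
Let $U$ be a ball of radius $2\eps\ell$, and let $i\neq j$. By incommensurability some vector $u$ of the $j$th lattice has infinite order modulo the $i$th. For fixed $m$ and small $\rho$, a progression $y,y+u,\dots,y+mu$ then has at most one term within distance $K$ of $\Lambda_i$. So only $o(H)$ points of $U$ are removed. By Markov's inequality it remains to show that a proportion $1-O(\eps)$ of the pairs $(z,y)\in(\Lambda_i\cap U)\times(\Lambda_j\cap U)$ is clear.

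For a direction $v$, rotate $v$ to $e_1$ and divide the first coordinate by $\ell$. The lattices $\Lambda_l^0$ become
\[
\Gamma_l(v)=\overline n_l^{-1/d}\,\Z^dM_lO_v\operatorname{diag}(a^{1-d},a,\dots,a),\qquad O_v\in\SO(d).
\]
By \cite[Theorem 9]{MS}, for random $v$ the tuple $(\Gamma_1(v),\dots,\Gamma_N(v))$ converges in distribution to a tuple of independent Haar random lattices. For almost every tuple, the translations orthogonal to $e_1$ act uniquely ergodically on $\prod_l\R^d/\Gamma_l$. Also, outside a set of measure $O(\eps)$, no $\Gamma_l$ has a non-zero vector in the cylinder $T=\{|x_1|\leq5\eps,\ |x_\perp|\leq6\}$.

Let $\Psi(v)$ be the sum of $|y-z|^{d-1}$ over the clear pairs for which $y$ lies within distance $1$ of the ray $z+\R_{>0}v$. Then $\int\Psi(v)\,dv$ is asymptotically a fixed constant times the number of clear pairs. Suppose for a moment that the lattices are shifted independently and uniformly, and have no non-zero vector in $T$. Then $\Lambda_i$ and $\Lambda_j$ cannot obstruct a pair as above, and another lattice does so with probability $O(\eps)$. So the mean of $\Psi(v)$ is $1-O(\eps)$ times the mean of the same sum over all pairs.

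In the new coordinates $U$ has width $4\eps\ell\to\infty$ orthogonally to $e_1$. Thus $\Psi(v)$ is a sum of local counts over a large set of translations. Minorise these counts by continuous functions. By unique ergodicity, there are an open set of tuples of measure $1-O(\eps)$ and a fixed large cube of translations, over which the average is within a factor $1+O(\eps)$ of the mean, for all shifts. Our tuple lies in this set for a proportion $1-O(\eps)$ of directions. Integrating over $v$ gives the claim.
\end{proof}

We let $\cG$ be the set of good points. The small constant $\eta$ is fixed in Section \ref{sec:renew}. Given $\theta>0$, the following holds if $\eta$ is small enough.
\begin{enumerate}
\item[(G)] Every cone of angle $\theta$ with apex $z\in\cG$ contains $\gg\ell^{d-1}$ good points which form a clear pair with $z$ and have distance between $\eps\ell/2$ and $\eps\ell$ from it.
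\end{enumerate}

\section{Shortest polygons}\label{sec:poly}

Let $z_0,\dots,z_n\in\cZ$ with $z_j\neq z_{j+1}$. A \emph{polygon} with this itinerary is a minimiser of $\sum|q_{j+1}-q_j|$ subject to $|q_j-z_j|\leq1$, with prescribed $q_0$ and $q_n$. Write $q_{j+1}-q_j=\tau_jv_j$ with $|v_j|=1$. By convexity, minimisers are characterised by
\begin{equation}\label{lagr}
v_j-v_{j-1}=2c_j(q_j-z_j),\qquad c_j\geq0\qquad(0<j<n),
\end{equation}
where $c_j=0$ unless $|q_j-z_j|=1$. Put $c_0=v_0\cdot(q_0-z_0)$ and $c_n=-v_{n-1}\cdot(q_n-z_n)$. Define the \emph{clearance}
\[
m_j=\min\bigl(1,\dist([q_j,q_{j+1}],\cZ\setminus\{z_j,z_{j+1}\})-1\bigr).
\]
The billiard orbits without tangencies are the polygons with endpoints on the spheres and all $c_j,m_j>0$. For them, $c_j$ is the cosine of the angle of reflection.

An index $0<j<n$ is \emph{regular} if the angle between $z_j-z_{j-1}$ and $z_{j+1}-z_j$ is at least $3K^{-1/2}$. Then $c_j\geq K^{-1/2}$, while otherwise $c_j\leq2K^{-1/2}$. We write $\Delta$ for differences between two polygons.

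\begin{lem}\label{contr}
Consider two polygons with the same itinerary. Let $r_j$ be the smaller of the numbers of regular indices in $(0,j)$ and in $(j,n)$, where a side is disregarded if the endpoints on that side coincide. Then for $0<j<n$,
\[
(c_j+c_j')|\Delta q_j|^2+K|\Delta v_{j-1}|^2+K|\Delta v_j|^2\ll K^{-1-r_j/4}.
\]
\end{lem}

\begin{proof}
Put $I_j^-=\Delta v_{j-1}\cdot\Delta q_j$ and $I_j^+=\Delta v_j\cdot\Delta q_j$. These are $O(1/K)$. By \eqref{lagr},
\begin{equation}\label{mono}
I_j^+-I_j^-\geq(c_j+c'_j)|\Delta q_j|^2,\qquad I_{j+1}^--I_j^+=\tfrac12(\tau_j+\tau_j')|\Delta v_j|^2 .
\end{equation}
So the sequence $I_0^+,I_1^-,I_1^+,\dots$ increases. For regular $j$ we get $I^-_{j+1}-I_j^-\geq K^{1/4}|I_j^+|$. Thus a positive value grows by a factor $K^{1/4}$ at each later regular index, and $I^-_{j+1}\leq CK^{-1-r_j/4}$. Symmetrically, $I_{j-1}^+\geq-CK^{-1-r_j/4}$. The left side of the assertion is $\ll I^-_{j+1}-I^+_{j-1}$.
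\end{proof}

In particular an orbit is determined by its itinerary and endpoints. In the coordinates $(q_0,q_n)$, the Liouville measure is
\begin{equation}\label{dens}
\frac{c_0c_n}{J}\,dq_0\,dq_n,\qquad J=\tau_0^{d-1}\prod_{0<j<n}\det(1+\tau_jB_j).
\end{equation}
Here $B_j$ is the curvature of the wave front issued from $q_0$, just after collision $j$; see e.g.\ \cite{BCST}. It is a symmetric matrix with kernel $\R v_j$. It is obtained from the incoming curvature $B_j^-$ by reflecting and adding a matrix $\Theta_j$. On $v_j^\perp$, the latter has eigenvalue $2/c_j$ in the plane of reflection and $2c_j$ in the other directions. Moreover $B_1^-=1/\tau_0$ on $v_0^\perp$, and $B^-_{j+1}=B_j(1+\tau_jB_j)^{-1}$, so that $\|B_j^-\|\ll1/K$. We use these formulas for any polygon whose interior $c_j$ are positive.

A polygon is \emph{tempered at $n$} if, for all $0<j<n$, we have $c_j,m_{j-1}\geq K^{-(n-j)/100}$ and the interval $(j,n)$ contains at least $(n-j)/2-1$ regular indices.

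\begin{lem}\label{dist}
Suppose two polygons start at the same point and have the same itinerary up to index $n$, and the first is tempered at $n$. Then for $0<j<n$ their $c_j$ and $m_{j-1}$ agree up to a factor $1+o(1)$, and for $s\geq1$,
\begin{equation}\label{disteq}
\sum_{j\leq n-s}|\Delta\log\det(1+\tau_jB_j)|\ll K^{-s/50}.
\end{equation}
The same bound holds for the sum over $j\geq n+s$ if the polygons have positive interior $c_j$, end at the same point and have the same itinerary from index $n$ on, and the time reverse of the first is tempered at $n$.
\end{lem}

\begin{proof}
Put $s_j=|j-n|$. Lemma \ref{contr} gives $|\Delta q_j|+|\Delta v_{j-1}|+|\Delta v_j|\ll c_j^{-1/2}K^{-1/2-r_j/8}$ with $r_j\geq s_j/2-1$. This implies the first assertion.

Write $(1+\tau B_j)^{-1}$ as the projection onto $v_j$ plus a matrix of norm at most $(1+2\tau c_j)^{-1}$. The resolvent identity then gives
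\[
\|\Delta B^-_{j+1}\|\leq\frac{\|\Delta B_j\|}{1+2\tau_jc_j}+O\Bigl(|\Delta v_j|+\frac{|\Delta\tau_j|}{\tau_j^2}\Bigr).
\]
The collision adds $O(c_j^{-2}(|\Delta q_j|+|\Delta v_j|))$ to $\|\Delta B_j^-\|$. So the error created at index $i$ is $\ll K^{s_i/40-1/2-r_i/8}$. It is never amplified, and it is damped by $K^{-1/8}$ at each later regular index.

In the first case, summing over $i\leq j$ gives $\|\Delta B_j\|\ll K^{-s_j/30}$. In the second case the initial error is $O(1/K)$, and each of the $s_j$ damped errors is $\ll K^{s_j/40-1/2-r_j/8}$, which gives the same bound. The non-zero eigenvalues of $B_j$ are at least $2c_j$. Hence the $j$th term of \eqref{disteq} is $\ll\|\Delta B_j\|/c_j+|\Delta\tau_j|/\tau_j\ll K^{-s_j/50}$.
\end{proof}

\section{Counting itineraries}\label{sec:count}

Let $\gamma=1/1000$. With $t_j=|z_{j+1}-z_j|$, we measure how atypical the $j$th step is by
\[
b_j=\log_K(1/c_j)+|\log_K(t_j/\ell)|,\qquad h_j=\log_K(1/m_j).
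\]

\begin{prop}\label{LD}
Fix $\delta>0$. Fix any point $q_0$ on a scatterer, and let $v_0$ have density proportional to $c_0$. Then, outside an event of probability at most $K^{C-\beta n}$,
\begin{enumerate}
\item[(a)] $\sum_{j<n}b_j\leq\delta n$;
\item[(b)] the intervals $[j-h_j/\gamma,\,j+h_j/\gamma]$ with $0\leq j<n$ and $h_j\geq\gamma$ cover at most $\delta n$ integers of $[0,n)$.
\end{enumerate}
Here $C$ and $\beta$ depend on $\delta$.
\end{prop}

\begin{proof}
The \emph{profile} of an orbit is the list of dyadic sizes of its $c_j$ and $t_j$. In this proof we identify these numbers with their dyadic sizes.

\emph{Step 1: weights.} Set $\sigma_0=1$ and
\[
\sigma_j=\min_{0\leq i<j}\Bigl(\frac1{t_i+\dots+t_{j-1}}+c_{i+1}+\dots+c_j\Bigr),\qquad p_j=\frac{c_j}{t_j}(1+\sigma_jt_j)^{2-d}.
\]
Since $z_j-z_i=\sum_{l=i}^{j-1}\tau_lv_l+O(1)$, equation \eqref{lagr} confines $v_j$ to a cone of angle $O(\sigma_j)$, determined by $z_0,\dots,z_j$ and the profile.

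Let $y$ be a Jacobi field which vanishes at $q_0$ and has length $1$ at collision $j$. Then
\[
\langle B_jy_j,y_j\rangle=\int|y'|^2+\sum_{0<l\leq j}\langle\Theta_ly_l,y_l\rangle .
\]
Considering the last flight on which $|y|=1/2$, we see that $B_j\gg\sigma_j$ on $v_j^\perp$. As also $B_j\geq\Theta_j$, we get $\det(1+\tau_jB_j)\gg1/p_j$. By \eqref{dens}, a given itinerary and profile of length $n$ have probability at most
\begin{equation}\label{weight}
C^nc_n\,p_0\cdots p_{n-1}.
\end{equation}

\emph{Step 2: one collision.} Fix the profile and $z_0,\dots,z_j$. Let $w_j$ be $p_j$ times the number of possible $z_{j+1}$. Writing $c,\sigma,t,c'$ for $c_j,\sigma_j,t_j,c_{j+1}$, we claim that
\begin{equation}\label{one}
w_j\ll c\Bigl(\frac1K+\frac{\sigma t}\ell\Bigr),\qquad w_j\ll c,\qquad w_j\ll(cc')^{-4d}\,\frac\ell t .
\end{equation}
The first bound follows from \eqref{cone}.

For the second we may assume $\sigma t\geq\ell$, and must show that there are $O(t(\sigma t)^{d-2})$ targets in each $\Lambda_i$. Divide the cone into cells of angle $1/t$. By \eqref{dualsum}, only $O(\ell(\sigma t)^{d-2})$ cells contain a $(1,t)$-flat direction. The targets in one cell lie in a cylinder of length $O(t)$ and radius $O(1)$. If its direction is not $(i,t)$-flat, then such a cylinder contains a fundamental domain for $\Lambda_i^0$, and there are $O(t/\ell)$ targets in the cell. This contribution is acceptable.

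Otherwise the targets $y$ satisfy $|k\cdot(y-z_j)|\ll1$ for a primitive $k\in\Lambda_i^*$ with $|k|\leq C$. For each $k$ they lie on $O(1)$ lattice hyperplanes. The lattice in such a hyperplane has covolume $\asymp\ell|k|$ and minimal length $\gg a$, so its covering radius is $O(a^2)=O(\sigma t)$. It thus has $O(t(\sigma t)^{d-2}/(\ell|k|))$ points in the cone. Summing by \eqref{dualsum} gives the second bound.

For the third bound, note that a ray which hits a ball with cosine $c'$ would penetrate it to a depth $\gg c'^2$. Two such rays which stay within a small multiple of $c'^2$ of each other therefore hit the same ball. At this resolution there are $O(c'^{2-2d})$ starting points and, by \eqref{dualsum}, $O(c'^{2-2d}t^{d-2}\ell)$ flat directions. Since $p_j\leq c^{3-d}t^{1-d}$, the claim follows.

A geometric mean of the bounds \eqref{one} gives
\[
w_j\ll(c_j/c_{j+1})^{1/4}K^{-\alpha b_j},\qquad\alpha=\kappa/(20d).
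\]
The sum of $K^{-\alpha b_j/2}$ over all dyadic $c_j$ and $t_j$ is $O(1)$. So by \eqref{weight}, (a) fails with probability at most $(CK^{-\alpha\delta/2})^n$.

For (b) we may assume $n$ is large. We use itineraries of length $3n$. By (a) we may restrict to profiles with $\sum b_j\leq\delta'n$, where $\delta'$ is as small as we please. There are at most $C^nK^{\delta'n}$ of these, apart from the last cosine, which is summed using \eqref{weight}. We will select disjoint blocks of indices, in at most $C^n$ ways, on which the total weight is small. Outside the blocks we use $w_j\ll1$.

\emph{Step 3: a near miss.} Let $\eps'$ be a small multiple of $\gamma$. Suppose $j\geq2$, $h_j\geq\gamma$ and $b_{j-2},\dots,b_{j+1}\leq\eps'$. Given the itinerary up to $z_{j-2}$, we claim that the sum of $p_{j-2}\cdots p_{j+1}$ over the possible $z_{j-1},\dots,z_{j+2}$ is at most $K^{-\gamma/2}$.

Each of the four weights is at most $K^{O(\eps')}\ell^{1-d}$, and there are $K^{O(\eps')}\ell^{2d-2}$ choices of $(z_j,z_{j+1})$. Let $x,x'$ be the components of $q_j-z_j$ and $q_{j+1}-z_{j+1}$ orthogonal to $z_{j+1}-z_j$. If $x'-x$ is fixed up to $K^{-\gamma}$, then $\dist(x,A)=1+O(K^{-\gamma})$ for a fixed finite set $A\subset\R^{d-1}$. By Kneser's inequality \cite{Kneser}, the volume of the $r$-neighbourhood of a set, divided by $r^{d-1}$, is non-increasing in $r$. So these $x$ have measure $O(K^{-\gamma})$. Thus $(x,x')$ lies in one of $O(K^{\gamma(2d-3)})$ cubes of side $K^{-\gamma}$.

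Each cube determines $v_{j-1}$ and $v_{j+1}$ up to $O(K^{\eps'-\gamma})$. By \eqref{cone}, it leaves $K^{O(\eps')-\gamma(2d-2)}\ell^{2d-2}$ choices of $(z_{j-1},z_{j+2})$. The total weight is $K^{O(\eps')-\gamma}$, as claimed.

\emph{Step 4: a very near miss.} Suppose $m_j\leq\varrho:=\prod_{i=j}^{j+r}c_i/(Ct_i)$, with $C$ large. Given the itinerary up to $z_{j+1}$, we bound the sum of $p_{j+1}\cdots p_{j+r}$ over the next $r$ centres.

There are $O(t_j)$ choices for the centre $y$ which is nearly hit. Let $x$ be the point of the flight closest to $y$. For two such orbits $I_j^+\geq0$, by \eqref{mono}. Hence $\Delta v_j\cdot\Delta x\gg K|\Delta v_j|^2$, and so $|\Delta v_j|\ll|\Delta x|/K$. Since $x-y$ is orthogonal to $v_j$, the component of $\Delta x$ along $z_{j+1}-z_j$ is $O(|\Delta x|/K)$. As $1\leq|x-y|\leq1+\varrho$, the points $x$ lie within $O(\varrho)$ of a Lipschitz graph over a $(d-2)$-sphere. So the orbits fall into $O(\varrho^{2-d})$ classes, in each of which $x$ and $v_j$ vary by $O(\varrho)$.

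Collision $i$ and the following flight multiply the distance between two orbits with the given profile by $O(t_i/c_i)$. So two orbits in one class stay within distance $1$ for $r$ steps, as long as their itineraries agree. This leaves $O(1+t_i/a)$ choices for $z_{i+1}$. Using $p_i\leq c_i^{3-d}t_i^{1-d}$, the total weight is at most
\begin{equation}\label{deep}
C^{r}t_j\varrho^{2-d}\prod_{i=j+1}^{j+r}\Bigl(1+\frac{t_i}a\Bigr)c_i^{3-d}t_i^{1-d}\leq K^{C_1+C_1(b_j+\dots+b_{j+r})-r/2},
\end{equation}
where $C_1$ depends only on $d$ and $\kappa$.

\emph{Step 5: conclusion.} Let $r(j)=\lfloor\min(h_j,n)/(2d/\kappa+4)\rfloor$, and call $j$ deep if $r(j)\geq4C_1$. If (b) fails, then the intervals of the deep indices, or those of the other indices, cover $\delta n/2$ points.

In the first case, Vitali's lemma gives disjoint blocks $[j,j+r(j)]$, with $j$ deep, of total length at least $\beta n$. Discard the blocks on which the average of $b_i$ exceeds $1$; their total length is at most $\delta'n$. The others satisfy the hypothesis of Step 4, and by \eqref{deep} they contribute a factor $K^{C\delta'n-\beta n}$.

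In the second case the intervals have bounded length, so at least $\beta n$ indices have $h_j\geq\gamma$. All but $O(1+\delta'n)$ of them satisfy the hypotheses of Step 3, and a quarter of these have disjoint blocks.

In both cases $\beta$ is independent of $\delta'$. Taking $\delta'$ small proves (b).
\end{proof}

Call a time $i$ \emph{calm} if
\begin{equation}\label{calm}
\sum_{|j-i|\leq r}b_j\leq\gamma(r+1)\quad(r\geq0),\qquad h_j\leq\gamma(|j-i|+1)\quad(j\in\Z).
\end{equation}
Apply Proposition \ref{LD} on the intervals $[-m,m)$ for all $m\geq2n$, and use the maximal inequality for the sums in \eqref{calm}. We find that for every $\delta>0$ and small $\rho$,
\begin{equation}\label{calmLD}
\mu\bigl(\text{more than $\delta n$ times in $[0,n)$ are not calm}\bigr)\ll_\delta\e^{-n}.
\end{equation}

\section{Renewal times}\label{sec:renew}

For an itinerary $(z_j)$, let $R_k$ be the least $R\geq1$ with the following two properties:
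\begin{itemize}
\item each of the intervals $(k-R,k]$ and $[k,k+R)$ contains at least $R/2$ regular indices;
\item \emph{every} polygon with itinerary $z_{k-R},\dots,z_{k+R}$ has $c_k,m_{k-1},m_k\geq K^{-R/200}$.
\end{itemize}
Whether $R_k=R$ depends only on $z_{k-R},\dots,z_{k+R}$. For an orbit and $R\geq2$,
\begin{equation}\label{window}
\sum_{|j-k|\leq R}b_j\leq3\gamma R\ \text{ and }\ h_{k-1},h_k\leq3\gamma R\quad\Longrightarrow\quad R_k\leq R .
\end{equation}
Indeed, an irregular index has $b_j\geq1/3$, so there are at most $R/100$ of them in the window. By Lemma \ref{contr}, every polygon is then within $K^{-R/10}$ of the orbit at the indices $k-1,k,k+1$.

Let $\cC$ be the cone of vectors making an angle at most $\pi/8$ with $e_1$. A time $i$ is a \emph{cut} if $z_i\in\cG$, both pairs $(z_i,z_{i\pm1})$ are clear, $z_{i\pm1}-z_i\in\cC$, and $R_k\leq|k-i|$ for all $k\neq i$. Note that then $R_i=1$.

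\begin{lem}\label{cuts}
With $\mu$-probability $1-O(\e^{-\beta n})$ there are at least $\beta n$ cuts in $[0,n)$.
\end{lem}

\begin{proof}
Call $i$ a \emph{candidate} if $z_i\in\cG$, $z_{i\pm1}-z_i\in\cC$, the four consecutive pairs in $z_{i-2},\dots,z_{i+2}$ are clear, and the itinerary turns by at least $\pi/8$ at $i\pm1$. Then $R_{i\pm1}=1$. By \eqref{window}, a calm candidate is a cut. In view of \eqref{calmLD}, it suffices to produce $\beta n$ candidates.

Let $\cF_k$ be generated by the configuration, $q_0$ and $z_1,\dots,z_k$. On an atom of $\cF_k$, the direction $v_k$ determines the orbit, by \eqref{mono}. Call an orbit \emph{ready} at $k$ if $c_j,m_{j-1}\gg K^{-2\gamma(k-j+1)}$ for all the collisions and flights from time $0$ to time $k$, and its regular indices are as for a polygon tempered at $k$. This holds if $k$ is calm.

Take a ready orbit and move $q_k$ on its sphere. By Lemma \ref{dist} the polygon remains an orbit, and since $B_k\geq2c_k$ we have $|dq_k|\leq c_k^{-2}|dv_k|$. Hence all directions $v_k$ in a cone of angle $\theta=C^{-1}\min(c_k,m_{k-1})^3\geq K^{-1/100}$ are attained within the atom. We call this cone the \emph{beam} around the orbit. On it, the $c_j$, the $m_j$ and the density $c_0/(J\det B_k)$ of $v_k$ vary by at most a factor $2$. Also $q_k$ is a $K^{1/100}$-Lipschitz function of $v_k$.

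We claim that in any beam, time $k+5$ is a candidate with probability $\gg1$. By Lemma \ref{flat}, nine tenths of the beam hit a scatterer within distance $C_2\ell$, for a suitable constant $C_2$. The rays passing within $m$ of tangency to a ball at distance $s$ have measure $O(ms^{1-d})$. By \eqref{cone}, the sum over all balls within distance $C_2\ell$ is $O(m\theta^{d-1})$. So four fifths of the beam have, in addition, $c_{k+1},m_k\geq m_*$, for a constant $m_*>0$. Each of these orbits is the centre of a beam at time $k+1$ of angle at least a constant $\theta_*$. The constants $C_2,m_*,\theta_*$ do not depend on $\eta$.

Repeat the argument in the new beam. By Lemma \ref{good}, the balls within distance $C_2\ell$ which are not good subtend a total solid angle $O(\eta)$. If $\eta$ is small, half of the beam therefore leads to beams of angle at least $\theta_*$ on good scatterers. From such a beam, (G) provides $\gg\ell^{5(d-1)}$ continuations by five clear flights, turning by at least $\pi/8$ between successive flights, for which $k+5$ is a candidate. By \eqref{dens} and Lemma \ref{dist}, each has conditional probability $\gg\ell^{-5(d-1)}$. Besicovitch's covering theorem, applied to the beams in each atom, combines the three stages and proves the claim.

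Let $A_k$ be the union of the atoms of $\cF_{k+1}$ containing an orbit for which $k$ is calm. On such an atom $v_k$ varies by $O(1/K)$, so all its orbits are ready. Let $A_k'\in\cF_{k+7}$ be the event that $k+5$ is a candidate. One more covering argument gives $\mu(A'_k\mid\cF_k)\geq\beta\mu(A_k\mid\cF_k)$, and hence
\[
\E\bigl(\exp(\tfrac\beta4 1_{A_k}-1_{A'_k})\mid\cF_k\bigr)\leq1 .
\]
Multiply these inequalities along each residue class modulo $7$. By \eqref{calmLD}, at least half of the $A_k$ occur, outside an exponentially small event. Markov's inequality finishes the proof.
\end{proof}

A finite itinerary $z_0,\dots,z_n$ is a \emph{string} if $z_0,z_n\in\cG$, its first and last pairs are clear, $z_1-z_0$ and $z_{n-1}-z_n$ lie in $\cC$, and $R_k\leq\min(k,n-k)$ for $0<k<n$. Its length $n$ is at least $2$. A \emph{word} is a string which is not a concatenation of two strings.

The cuts divide almost every itinerary into words. Conversely, since $R_k$ is determined inside its window, strings with matching ends can be concatenated freely. In a doubly infinite concatenation of words, the cuts are exactly the junctions. Every polygon of a string is tempered at each end and each junction, in both directions of time; to count regular indices, pass repeatedly from $k$ to $k\pm R_k$. By compactness and Lemma \ref{contr}, each doubly infinite concatenation is the itinerary of exactly one orbit.

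Fix the configuration. For a string $w$, let $\pi(w)$ be the $\lambda$-measure of the orbits which follow $w$ from time $0$ and have cuts at both its ends. For the empty string at $z$, let $\pi(z)$ be the measure of the cuts at $z$.

\begin{lem}\label{gibbs}
Let $u,w,u'$ be consecutive strings, where $w$ has length $|w|\geq0$. Then
\[
\pi(uwu')\,\pi(w)=\pi(uw)\,\pi(wu')\exp O(K^{-|w|/100}).
\]
\end{lem}

\begin{proof}
For strings $x,x'$, consider the set of all orbits with itinerary $xwx'$. Its measure is the integral of \eqref{dens} over the two end spheres, with $c_0,c_n$ replaced by their positive parts. Split the product $J$ in the middle of $w$. By Lemma \ref{dist}, the left half is independent of $x'$ and $q_n$, and the right half is independent of $x$ and $q_0$, up to a factor $\exp O(K^{-|w|/100})$. (If $w$ is empty, the factor at the junction is $\asymp\tau_j^{d-1}$.) By Lemma \ref{contr}, the corresponding changes in $c_0$ and $c_n$ are smaller still. So the measure has the form $F(x)G(x')\exp O(K^{-|w|/100})$.

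Put the origin of time at the start of $w$. For finite sets $A$ of strings $x$ and $B$ of strings $x'$, let $AwB$ be the union of the corresponding sets of orbits. This union is disjoint once we discard the strings which extend others. Hence
\[
\lambda(AwB)\,\lambda(A'wB')=\lambda(AwB')\,\lambda(A'wB)\exp O(K^{-|w|/100}).
\]
By decreasing limits, this extends to compact sets of infinite past and future sequences of words. By inner regularity it extends to Borel sets. Now let $A$ consist of the pasts ending in $u$ and $B$ of the futures beginning with $u'$, and let $A'$, $B'$ consist of all pasts and all futures.
\end{proof}

\begin{proof}[Proof of Theorem \ref{renewal}]
Let $(w_i)$ be the words of an orbit. For $i<j$ set
\[
\phi_{ij}=\log\frac{\pi(w_i\cdots w_j)\,\pi(w_{i+1}\cdots w_{j-1})}{\pi(w_i\cdots w_{j-1})\,\pi(w_{i+1}\cdots w_j)} .
\]
By Lemma \ref{gibbs}, $|\phi_{ij}|\leq C_32^{i-j}$ for a constant $C_3$. Join $w_i$ and $w_j$ by a bond with probability $1-\exp(-\phi_{ij}-C_32^{i-j})$, independently for all pairs. A \emph{renewal} is a cut over which no bond passes. This rule has the required invariance properties.

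The bonds are dominated by independent bonds with probabilities $1-\exp(-2C_32^{i-j})$, which do not depend on the orbit. For these, the distance by which the bonds from the left overshoot a given cut is a Markov chain. It decreases by one at each step, except for jumps with exponential tails. So the probability that $m$ consecutive cuts are all covered is $O(\e^{-\beta m})$. With Lemma \ref{cuts} this gives (i).

Consider a cut at $z$ between $w_0$ and $w_1$. The sum of $\phi_{ij}$ over $-n<i\leq0<j\leq n$ telescopes. Therefore the measure of the event that this cut is a renewal, and the surrounding words are $w_{1-n},\dots,w_n$, equals
\[
\exp\Bigl(-C_3\sum_{m\geq1}m2^{-m}+O(n2^{-n})\Bigr)\,\frac{\pi(w_{1-n}\cdots w_0)\,\pi(w_1\cdots w_n)}{\pi(z)} .
\]
Letting $n\to\infty$, we see that the past and future words are independent, given the renewal. The bonds on each side depend only on the words on that side. This proves (ii).

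For (iii), take $\eps_0=\eps/400$. The first statement follows from Lemma \ref{good} if $\eta$ is small. Let $z\in\Lambda_i$ and $z'\in\Lambda_j$ be as in (iii). Choose $y\in\Lambda_j$ and $y'\in\Lambda_i$ within distance $\eps\ell/100$ of the points $z+\frac12\eps\ell(e_1\pm e_2/10)$, respectively. If $\eta$ is small, most $y$ are good and form a clear pair with $z$. For each of these, most $y'$ lie in $\cZ$ and form clear pairs with both $y$ and $z'$. This gives $\gg\ell^{2(d-1)}$ words $w=(z,y,y',z')$. Both ends of a word are renewals with conditional probability $\gg1$, so it remains to show that $\pi(w)\gg\ell^{-3(d-1)}$.

Using (G), extend $w$ on each side by $n_0$ clear flights, the first in a direction of $\cC$, with turns of at least $\pi/8$. By \eqref{dens}, the orbits following such an extension have total measure $\gg_{n_0}\ell^{-3(d-1)}$. They have cuts at both ends of $w$, unless $R_k>s$ for some index $k$ at a distance $s\geq n_0$ from $w$. By \eqref{window} and Proposition \ref{LD}, applied forwards from $z'$ and backwards from $z$, the orbits with such an index have measure $\ll K^{C-\beta n_0}$. This is $o(\ell^{-3(d-1)})$ if the constant $n_0$ is large enough. Thus (iii) holds.
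\end{proof}

This completes the proofs of Theorems \ref{fixed} and \ref{joint}.

\end{document}
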